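# Torsion in the Chow group of a smooth hypersurface

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every degree $d\ge 3$ there are smooth complex hypersurfaces whose Chow group has infinitely many elements of each prime order.

Let $X\subset \mathbb P^{n+1}$ be a smooth complex hypersurface of degree $d\geq 3$ and let $l$ be a prime. We study the groups
$$CH^r(X)[l^\infty]\qquad\text{and}\qquad CH^r(X)\otimes \mathbb Q_l/\mathbb Z_l. \tag{1}$$
The *corank* of an $l$-primary group is the number of copies of $\mathbb Q_l/\mathbb Z_l$ in its maximal divisible subgroup.

For arbitrary smooth projective varieties these groups can have infinite corank. Schoen proved this [Sch1], [Sch2], building on Bloch and Esnault [Bl-Es]. Further infiniteness results are in [Ro-Sr], [To], [Di], [Sca] and [Schr]. The published examples with infinite $l$-torsion that we know are built from products in which one factor has torsion in its Picard group. A hypersurface of dimension at least two is simply connected and has torsion-free cohomology, so one may ask whether the $l$-torsion in its Chow group must be finite. The infinite generation theorems of [Cl] and [Al-Co] concern rank and do not decide this.

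The answer is negative in every degree $d\ge3$. For instance, if $t\in\mathbb C$ is transcendental, the Calabi–Yau fourfold
$$x_0^6+x_1^6+\dots+x_5^6+t\,x_4^3x_5^3=0 \tag{2}$$
has infinitely many one-cycle classes of order $l$ for each $l>5$. Dimension four is the least possible. More generally, let
$$\nu(d,n)=n-2\lfloor (n+1)/d\rfloor$$
be the level of the Hodge structure $H^n(X)$. For $d=3$, for $d=4$, and for all multiples of $6$, we show that infinite corank occurs in (1), for some $X$, $r$ and $l$, if and only if $\nu(d,n)\geq 3$. We also find infinite torsion on hyperkähler varieties.

We transport cycles from products of elliptic curves by correspondences with rational coefficients. We first explain why the denominators do no harm.

## Construction of two invariants of motives

Varieties are over $\mathbb C$. Cohomology and Chow motives have rational coefficients, while Chow groups are integral. The motive $h(Y)(r)=(Y,\Delta,r)$ has cohomology $H^*(Y)(r)$.

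For an abelian group $B$ set $V(B)=\operatorname{Hom}(\mathbb Q_l/\mathbb Z_l,B)\otimes\mathbb Q$. This functor is additive and left exact, and $\dim_{\mathbb Q_l}V(B)$ is finite exactly when $B[l^\infty]$ has finite corank. Integral correspondences act on $V(CH^*(Y))$ and on $V(CH^*(Y)\otimes\mathbb Q_l/\mathbb Z_l)$. Since these are $\mathbb Q$-vector spaces, rational correspondences act as well. We obtain two additive functors on motives $M=(Y,p,r)$:
$$T(M)=p\,V\big(CH^r(Y)\big),\qquad U(M)=p\,V\big(CH^r(Y)\otimes\mathbb Q_l/\mathbb Z_l\big).$$

For $Y$ smooth and projective, $CH^r(Y)[l]$ is finite if $r\le 2$ [Co-Sa-So, Corollaire 4] or $r\geq\dim Y$ [Ro]. In particular it is finite for all $r$ when $\dim Y\le3$. If $r\le1$ or $r\ge\dim Y$, then $CH^r(Y)$ is an extension of a finitely generated group by a divisible group. Thus
$$T(h(Y)(r))\text{ and }U(h(Y)(r))\text{ are finite dimensional if } r\le 1\text{ or } r\geq\dim Y. \tag{3}$$

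**Lemma 1.** *Let $W$ be a smooth projective variety defined over a finitely generated field $k_0\subset\mathbb C$, and let $M$ be a direct summand of $h(W)(r)$. Let $E'$ be an elliptic curve with $j(E')$ transcendental over $k_0$. Then $U(M)$ embeds in $T(M\otimes h^1(E')(1))$.*

*Proof.* Let $K$ be the algebraic closure of $k_0(j(E'))$ in $\mathbb C$. Schoen's theorem [Sch1, 0.2], in the form used in [Sch3, Lemma 2], says that the exterior product
$$CH^r(W_{\bar k_0})\otimes CH^1(E'_K)[l^\infty]\longrightarrow CH^{r+1}(W_K\times E'_K)$$
is injective. An extension of algebraically closed fields induces isomorphisms on the torsion of Chow groups and on Chow groups modulo $l^m$ [Le]. So the same map is injective over $\mathbb C$.

An embedding $\mathbb Q_l/\mathbb Z_l\subset \operatorname{Pic}^0(E')$ now gives an injection
$$U(h(W)(r))\longrightarrow T(h(W\times E')(r+1)).$$
The projector $\pi^1$ defining $h^1(E')$ is the identity on $\operatorname{Pic}^0(E')$. Hence the injection intertwines any self-correspondence $\gamma$ of $W$ with $\gamma\otimes\pi^1$. Apply this to the projector defining $M$. $\square$

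Let $\mathcal E$ be the category of direct summands of finite sums of Tate twists of motives of products of elliptic curves. It is closed under duals and tensor products. We use two known facts about it.

(a) Every morphism of Hodge structures $H(M)\to H(M')$, with $M,M'\in\mathcal E$, comes from a morphism of motives. This is the Hodge conjecture for products of elliptic curves [Go, §3].

(b) An endomorphism of $M\in\mathcal E$ which is zero on $H(M)$ is nilpotent [Ki, 7.5].

Idempotents lift modulo nil ideals, so every Hodge substructure of $H(M)$ is the cohomology of a summand of $M$.

For a smooth hypersurface $X\subset\mathbb P^{n+1}$, $n\geq0$, write $P(X)$ for the primitive cohomology, that is, the kernel of the Gysin map $H^n(X)\to H^{n+2}(\mathbb P^{n+1})$. Say that $M\in\mathcal E$ *occurs in* $X$ if, for some $r$, a morphism $\phi:M\to h(X)(r)$ maps $H(M)$ injectively into $P(X)(r)$.

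**Lemma 2.** *Let $M,M'\in\mathcal E$.*

*(i) If $H(M)$ embeds in $H(M')$ as a Hodge structure, then $M$ is a direct summand of $M'$.*

*(ii) If $M$ occurs in $X$, then $M$ is a direct summand of $h(X)(r)$, with $r$ as above.*

*Proof.* (i) Polarizable Hodge structures are semisimple. By (a) there are $\alpha:M\to M'$ and $\beta:M'\to M$ with $\beta\alpha=1$ on cohomology. By (b), $\beta\alpha$ is invertible.

(ii) Let $\psi:h(X)(r)\to M^\vee(2r-n)$ be the transpose of $\phi$. On cohomology, $\psi\phi$ is given by the intersection form restricted to the image of $H(M)$. By the Hodge–Riemann relations this form is non-degenerate on every Hodge substructure of $P(X)$. So (a) gives a morphism $\beta$ with $\beta\psi\phi=1$ on cohomology. By (b), $\beta\psi\phi$ is invertible. $\square$

## A finiteness result

The following consequence of known theorems shows where examples cannot exist.

**Proposition.** *If $\nu(d,n)\le2$, then both groups in* (1) *have finite corank for all $r$ and $l$.*

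*Proof.* For $n\le2$ use (3). In each remaining case there is an integer $c$ with $n\le 2c+2$ such that $CH_i(X)\otimes\mathbb Q\simeq\mathbb Q$ for $0\le i<c$:

| $(d,n)$ | $c$ | reference |
|---|---|---|
| $(3,3),(3,4),(4,3),(4,4),(5,4)$ | $1$ | [Es-Le-Vi] |
| $(3,5),(3,6)$ | $2$ | [Es-Le-Vi] |
| $(3,8)$ | $3$ | [Ot] |

The decomposition of the diagonal [Vo, Theorem 10.29] gives $\Delta=\Delta_0+\Gamma$ in $CH^n(X\times X)\otimes\mathbb Q$. Here $\Delta_0$ is a sum of exterior products of cycles. The cycle $\Gamma$ is pushed forward from $X\times Z$, for some morphism $Z\to X$ with $Z$ smooth and projective of pure dimension $n-c$.

Let $\Phi$ be $T$ or $U$. On $\Phi(h(X)(r))$ the cycle $\Delta_0$ and its transpose act with finite rank. The action of $\Gamma$ factors through $\Phi(h(Z)(r-c))$, and that of ${}^t\Gamma$ factors through $\Phi(h(Z)(r))$. By (3), the first space is finite dimensional if $r\le c+1$. The second is finite dimensional if $r\geq c+2$, since $c+2\ge\dim Z$. As $\Delta={}^t\Delta$, the identity of $\Phi(h(X)(r))$ has finite rank in either case. $\square$

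## The main result

**Theorem 1.** *Assume one of the following:*

*(i) $d\geq3$, and $n=7$ or $n\geq9$;*

*(ii) $d\ge4$ is even and $n\geq5$;*

*(iii) $6\mid d$, $n\geq3$ and $l>5$.*

*Set $r=\lfloor n/2\rfloor+1$. There is a smooth hypersurface $X\subset\mathbb P^{n+1}$ of degree $d$, independent of $l$, with the following property. If $n$ is even, $CH^r(X)[l^\infty]$ has infinite corank. If $n$ is odd, $CH^r(X)\otimes\mathbb Q_l/\mathbb Z_l$ has infinite corank.*

The range of $n$ in (i) for $d=3$, in (ii) for $d=4$, and in (iii) is exactly the range $\nu(d,n)\geq3$.

*Proof.* We isolate motives in $\mathcal E$ on which $U$ or $T$ is infinite dimensional. We then make them occur in hypersurfaces whose equation is a sum of forms in disjoint sets of variables.

Let $W=E_1\times E_2\times E_3$ be a product of elliptic curves. The group $CH^2(W)/l$ is known to be infinite in the following two cases.

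(A) Each $E_i$ is the Fermat cubic and $l>5$. This is [Sch2] for $l\equiv1 \bmod 3$ and [Sca] in general. These results over $\bar{\mathbb Q}$ pass to $\mathbb C$ by [Le].

(B) The $E_i$ are very general and $l$ is arbitrary [Di].

We use (A) for part (iii). Either case will do for (i) and (ii), and (B) is needed only to include $l\le5$.

For elliptic curves $D,D'$ let $h_{tr}(D,D')$ be a summand of $h^1(D)\otimes h^1(D')$ whose cohomology is the orthogonal complement of the Hodge classes. This Hodge structure is irreducible, because $h^{2,0}=1$. The complementary summand is a sum of Tate motives. Choose $E'$ as in Lemma 1 and set
$$M=h_{tr}(E_1,E_2)\otimes h^1(E_3),\qquad N=M\otimes h^1(E').$$
We claim that
$$U(M(2))\ \text{ and }\ T(N(3))\ \text{ are infinite dimensional.} \tag{4}$$

Put $B=CH^2(W)$. Since $B[l]$ is finite, so is $B_{tors}/l$. Hence $(B/B_{tors})/l$ is infinite. This group is the $l$-torsion of the divisible group $B\otimes\mathbb Q_l/\mathbb Z_l$, so $U(h(W)(2))$ is infinite dimensional. By the Künneth decomposition, $h(W)$ is the sum of $M$ and of Tate twists of summands of motives of varieties of dimension at most two. By (3), the latter contribute only finitely many dimensions. This proves the claim for $M$, and Lemma 1 gives it for $N$.

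The Hodge structures $H(M)$ and $H(N)$ have weights $3$ and $4$. If $M$ occurs in $X$, then Lemma 2 and a comparison of weights show that $M(2)$ is a summand of $h(X)(\frac{n+1}2)$. If $N$ occurs in $X$, then $N(3)$ is a summand of $h(X)(\frac n2+1)$. In either case (4) gives the conclusion of the theorem.

The next lemma is a form of the inductive structure of Shioda and Katsura [Sh-Ka, §1]. We give a direct proof.

**Lemma 3.** *Let $Y\subset\mathbb P^{a+1}$ and $Z\subset\mathbb P^{b+1}$ be smooth hypersurfaces of degree $d$, with $a,b\ge0$ and equations $F(x)$, $G(y)$. Let $Y*Z$ be the smooth hypersurface $F(x)+G(y)=0$, of dimension $a+b+2$. If $M_1$ occurs in $Y$ and $M_2$ occurs in $Z$, then $M_1\otimes M_2$ occurs in $Y*Z$.*

*Proof.* Write $X=Y*Z$ and $n=a+b+2$. Blow up $\mathbb P^{n+1}$ along the linear spaces $y=0$ and $x=0$. The result, $\tilde{\mathbb P}$, is a $\mathbb P^1$-bundle over $\mathbb P^{a+1}\times\mathbb P^{b+1}$, whose fibers are the lines $(\lambda x:\mu y)$. The strict transform $\tilde X$ has equation
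$$\lambda^dF(x)+\mu^dG(y)=0.$$
The map $\sigma:\tilde X\to X$ is the blow up along $Y\sqcup Z$. Its exceptional divisors are $Y\times\mathbb P^{b+1}$, where $\mu=0$, and $\mathbb P^{a+1}\times Z$, where $\lambda=0$.

Let $p:J\to Y\times Z$ be the restriction of the $\mathbb P^1$-bundle. Then $j:J\hookrightarrow\tilde X$ is a smooth divisor. On a fiber of $p$, the normal bundle of $J$ in $\tilde{\mathbb P}$ is trivial and $\mathcal O(\tilde X)$ has degree $d$. So the normal bundle of $J$ in $\tilde X$ has degree $-d$ on the fiber. For $\xi\in P(Y)\otimes P(Z)$ put $\theta=j_*p^*\xi\in H^n(\tilde X)$. The self-intersection formula gives
$$p_*j^*\theta=-d\,\xi .$$

The divisor $J$ meets each exceptional divisor transversally along $Y\times Z$. The restriction of $\theta$ to either exceptional divisor is therefore a Gysin image of $\xi$, and it vanishes because both factors of $\xi$ are primitive. The kernel of $\sigma_*$ is spanned by classes pushed forward from the exceptional divisors, so $\theta$ is orthogonal to it. Thus $\theta=\sigma^*\sigma_*\theta$, and $\xi\mapsto\sigma_*\theta$ is injective.

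Finally, the Gysin image of $\theta$ in $\tilde{\mathbb P}$ is the pullback of the Gysin image of $\xi$ in $\mathbb P^{a+1}\times\mathbb P^{b+1}$, which is zero. Hence $\sigma_*\theta\in P(X)$. The algebraic correspondence $\sigma_*j_*p^*$ therefore embeds $P(Y)\otimes P(Z)$ in $P(X)(1)$. $\square$

The unit motive occurs in a set of $d$ points of $\mathbb P^1$. By Lemma 3, a motive which occurs in dimension $n$ also occurs in dimension $n+2$. It remains to treat $n=7,10$ in (i), $n=5,6$ in (ii), and $n=3,4$ in (iii).

We need one more source of correspondences.

**Lemma 4.** *Let $A$ and $X$ be smooth projective varieties of dimension $n$. Let a finite group $G$ act faithfully on $A$, and let $X\dashrightarrow A/G$ be a dominant rational map. There is a morphism $h(A)\to h(X)$ which is non-zero on every holomorphic $n$-form $\omega$ with $\sum_{g\in G} g^*\omega\neq0$.*

*Proof.* Over a dense open subset of $X$, the fiber product $X\times_{A/G}A$ is a $G$-torsor. Choose a smooth projective compactification with morphisms $p$ to $A$ and $q$ to $X$. On the torsor we have $q^*q_*p^*\omega=p^*\sum g^*\omega$. This is non-zero because $p$ is dominant. $\square$

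**Plane curves.** Let $D$ be an elliptic curve and let $m\geq4$ be even. We first find a square-free polynomial $f$ of degree $m$ such that the curve $w^2=f(u)$ maps onto $D$.

Write $D$ as $v^2=q(e)$, where $q$ is a quartic with distinct roots $e_1,\dots,e_4$. If $m=4k$, take a polynomial $g$ of degree $k$ with simple roots. If $m=4k-2$, take $g$ of degree $k$ with a double root at $0$ and all other roots simple. Choose $\epsilon\neq0$ so that no $(e_i-e_1)/\epsilon$ with $i>1$ is a critical value of $g$. Then $q(e_1+\epsilon g(u))$ equals $f(u)$, respectively $u^2f(u)$, with $f$ as required. We also write $f(x,y)$ for the associated binary form.

If $d$ is even, take $m=d$. The smooth plane curve $z^d=f(x,y)$ covers $w^2=f$.

If $d$ is odd, take $m=d+1$ and change coordinates so that $f=y\,f_0(x,y)$. Consider the plane curve
$$z^{d-1}y=f_0(x,y).$$
At a singular point we would have $z=0$ or $y=0$. The first is impossible since $f_0$ is square-free. In the second case, $\partial f_0/\partial x=0$ forces $x=0$, since $y\nmid f_0$, and the derivative with respect to $y$ then forces $z=0$. So the curve is smooth. It covers $w^2=f$ by $w=z^{(d-1)/2}y$.

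Thus, for every $d\ge3$ and every $D$, the motive $h^1(D)$ occurs in a smooth plane curve $C(D)$ of degree $d$. By Lemma 3, $M$ occurs in the sevenfold $X_7=C(E_1)*C(E_2)*C(E_3)$, and $N$ occurs in the tenfold $X_7*C(E')$. This proves (i).

**Surfaces of even degree.** Let $d$ be even and let $D_1,D_2$ be elliptic curves. Choose square-free binary forms $f_i$ of degree $d$ such that $C_i:w_i^2=f_i(u_i,1)$ covers $D_i$. The surface
$$S(D_1,D_2):\quad f_1(x_1,y_1)=f_2(x_2,y_2)$$
is smooth. The formulas $u_i=x_i/y_i$ and $w_1/w_2=(y_2/y_1)^{d/2}$ define a dominant rational map to the quotient of $C_1\times C_2$ by the product of the two hyperelliptic involutions.

This involution fixes every holomorphic $2$-form. Lemma 4 therefore gives a morphism $h(D_1\times D_2)\to h(S(D_1,D_2))$ which is non-zero on $H^{2,0}$. The cohomology of $h_{tr}(D_1,D_2)$ is irreducible and not of Tate type, so it injects into the primitive cohomology. Hence $h_{tr}(D_1,D_2)$ occurs in $S(D_1,D_2)$.

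The curves $E_3$ and $E'$ are not isogenous, so $h_{tr}(E_3,E')=h^1(E_3)\otimes h^1(E')$. Thus $M$ occurs in the fivefold $S(E_1,E_2)*C(E_3)$, and $N$ occurs in the sixfold $S(E_1,E_2)*S(E_3,E')$. This proves (ii).

**Sextic threefolds and fourfolds.** Now let each $E_i$ be the Fermat cubic $E:z_1^3+z_2^3+z_3^3=0$. Since $E$ has complex multiplication,
$$H(M)=H_0\oplus H^1(E)(-1),$$
where $H_0$ has rank two and type $\{(3,0),(0,3)\}$. By Lemma 2, $M\simeq M_0\oplus h^1(E)(-1)$ with $H(M_0)=H_0$. By (3) and Lemma 1, assertion (4) holds for $M_0$ and $N_0=M_0\otimes h^1(E')$. It suffices to make these two motives occur.

The Hodge structure $H_0$ is irreducible, and so is $H(N_0)$. Otherwise $H(N_0)$ would be a sum of two polarized Hodge structures of rank two and weight four, and its Hodge group would be commutative. The Hodge group of $H_0$ is commutative too. Since $H^1(E')\subset H(N_0)\otimes H_0^\vee$, the curve $E'$ would have complex multiplication. This is impossible because $j(E')$ is transcendental.

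It is therefore enough to find a threefold $X_3$, a fourfold $X_4$, and morphisms
$$h(E^3)\to h(X_3),\qquad h(E^3\times E')\to h(X_4) \tag{5}$$
which are non-zero on holomorphic forms of top degree. We are free to choose $E'$, provided $j(E')$ is transcendental.

Suppose first that $d=6$. Fix a transcendental $t$ and put
$$f_1=f_2=x^6-y^6,\qquad f_3=x^6+tx^3y^3+y^6 .$$
Let $X_4$ be the smooth fourfold $\sum_{i=1}^3 f_i(x_i,y_i)=0$. It is isomorphic to (2). Let $C_i$ be the smooth projective curve $w_i^3=f_i(u_i,1)$. An element $(\zeta_1,\zeta_2,\zeta_3)$ of $G=\mu_3^3$ acts on
$$A=C_1\times C_2\times C_3\times E$$
by multiplying $w_i$ and $z_i$ by $\zeta_i$. The formulas
$$u_i=x_i/y_i,\qquad z_i=y_i^2w_i$$
define a rational map $X_4\dashrightarrow A/G$. It is dominant, since at a general point of $A$ they can be solved for $x_i$ and $y_i$.

A non-zero holomorphic form on $E$ transforms under $G$ by $\zeta_1\zeta_2\zeta_3$. For $i=1,2$, the functions $a=u^3+u^{-3}$ and $b=w^2/u^2$ map $C_i$ onto the curve $a^2=b^3+4$, which is isomorphic to $E$. The pullback of $db/a$ transforms by $\zeta_i^2$.

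On $C_3$ put $c=w/u$ and $s=u^3-u^{-3}$, and choose $\lambda$ with $\lambda^6=t^2-4$. Then $s^2=c^6-2tc^3+\lambda^6$. The functions $e=c+\lambda^2/c$ and $v=s(c+\lambda)/c^2$ map $C_3$ onto
$$E':\quad v^2=(e+2\lambda)(e^3-3\lambda^2e-2t).$$
After rescaling $e$, the quartic becomes $(e+2)(e^3-3e-2\tau)$, where $\tau=t/\lambda^3$ is transcendental. This quartic has distinct roots at $\tau=0$ and equals $(e+2)(e-2)(e+1)^2$ at $\tau=1$. Its $j$-invariant is thus an element of $\mathbb Q(\tau)$ with a pole at $\tau=1$, so $j(E')$ is transcendental. The pullback of $de/v$ is
$$c\,dc/s-\lambda\,dc/s,$$
and its two terms transform by $\zeta_3^2$ and $\zeta_3$.

Now pull back a non-zero holomorphic $4$-form along $A\to E\times E\times E'\times E$. Its component involving $c\,dc/s$ is non-zero and $G$-invariant, and its other component averages to zero. Lemma 4 gives the second morphism in (5).

For the first morphism let $X_3$ be $f_1(x_1,y_1)+f_2(x_2,y_2)+y_3^6=0$. Repeat the construction with $A=C_1\times C_2\times E$, $G=\mu_3^2$ and $z_3=y_3^2$. The pulled back $3$-form transforms by $\zeta_1^2\zeta_2^2\cdot\zeta_1\zeta_2=1$, so Lemma 4 applies again.

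For $d=6k$, replace each variable in the equations of $X_3$ and $X_4$ by its $k$-th power. The new hypersurfaces are smooth, because the binary forms remain square-free. They are finite covers of the old ones, so composing (5) with pullback gives the required morphisms. This proves (iii). $\square$

## Hyperkähler varieties

The motive $N$ also lies in the motives of the two standard series of hyperkähler varieties.

**Theorem 2.** *Let $E$ be the Fermat cubic and let $E'$ be an elliptic curve with transcendental $j$-invariant. Let $A=E\times E'$ and let $S$ be its Kummer surface. For $m\geq4$, let $X$ be the Hilbert scheme $S^{[m]}$ or the generalized Kummer variety $K_m(A)$, of dimension $2m$. Then $CH^{m+1}(X)[l^\infty]$ has infinite corank for every $l>5$.*

*Proof.* Form $N$ as above, in case (A). Put $H=H^1(E)$ and $H'=H^1(E')$. Then
$$H(N)\subset\operatorname{Sym}^2H\otimes H\otimes H'.$$
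By (4), it suffices to show that $N(2-m)$ is a summand of $h(X)$.

By [dC-Mi], $h(S^{[m]})$ is a direct sum indexed by the partitions of $m$. A partition with $k$ parts, of which $a_i$ are equal to $i$, contributes $h(\prod_i S^{(a_i)})(k-m)$, where $S^{(a)}$ denotes the symmetric power. The partition $(1,1,m-2)$ thus contributes $h(S^{(2)}\times S)(3-m)$, which lies in $\mathcal E$. Since $H\otimes H'\subset H^2(S)$, the cohomology of $S^{(2)}\times S$ contains
$$(\operatorname{Sym}^2H\otimes\operatorname{Sym}^2H')\otimes(H\otimes H').$$
This contains $H(N)(-1)$, because $H'(-1)\subset\operatorname{Sym}^2H'\otimes H'$. Now apply Lemma 2(i).

For $K_m(A)$ there is an analogous decomposition, indexed by the partitions of $m+1$ [Fu-Ti-Vi, §6]. The partition $(1,1,1,m-2)$ contributes $h(A'/\mathfrak S_3)(3-m)$, where
$$A'=\{(a_1,\dots,a_4)\in A^4:\ a_1+a_2+a_3+(m-2)a_4=0\}.$$
Projection to the first three factors is an $\mathfrak S_3$-equivariant isogeny $A'\to A^3$. So $h(A^{(3)})(3-m)$ is a summand of $h(K_m(A))$. The cohomology of $A^{(3)}$ contains
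$$H^1(A)\otimes H^2(A)\otimes H^3(A)\supset H\otimes(H\otimes H')\otimes H(-1)\supset H(N)(-1),$$
and Lemma 2(i) applies again. $\square$

**Remark.** The Proposition and Theorem 1 decide whether infinite corank occurs in (1) for all $(d,n)$ with $d\ge3$, with two sets of exceptions. These are the pairs of level at least three with $n\in\{3,4\}$ and $6\nmid d$, and those with $n\in\{5,6,8\}$ and $d$ odd. Our method does not produce infinite $l$-torsion on hypersurfaces of odd dimension. It also relies on equations of a special shape, so it says nothing about a very general hypersurface.

## References

[Al-Co] Albano, A. and Collino, A., *On the Griffiths group of the cubic sevenfold*, Math. Ann. **299** (1994), 715–726.

[Bl-Es] Bloch, S. and Esnault, H., *The coniveau filtration and non-divisibility for algebraic cycles*, Math. Ann. **304** (1996), 303–314.

[Cl] Clemens, H., *Homological equivalence, modulo algebraic equivalence, is not finitely generated*, Publ. Math. IHÉS **58** (1983), 19–38.

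[Co-Sa-So] Colliot-Thélène, J.-L., Sansuc, J.-J. and Soulé, C., *Torsion dans le groupe de Chow de codimension deux*, Duke Math. J. **50** (1983), 763–801.

[dC-Mi] de Cataldo, M. and Migliorini, L., *The Chow groups and the motive of the Hilbert scheme of points on a surface*, J. Algebra **251** (2002), 824–848.

[Di] Diaz, H., *Nondivisible cycles on products of very general Abelian varieties*, J. Algebraic Geom. **30** (2021).

[Es-Le-Vi] Esnault, H., Levine, M. and Viehweg, E., *Chow groups of projective varieties of very small degree*, Duke Math. J. **87** (1997), 29–58.

[Fu-Ti-Vi] Fu, L., Tian, Z. and Vial, C., *Motivic hyper-Kähler resolution conjecture, I: Generalized Kummer varieties*, Geom. Topol. **23** (2019), 427–492.

[Go] Gordon, B., *A survey of the Hodge conjecture for abelian varieties*, Appendix B in J. Lewis, A Survey of the Hodge Conjecture, 2nd ed., Amer. Math. Soc. (1999).

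[Ki] Kimura, S., *Chow groups are finite dimensional, in some sense*, Math. Ann. **331** (2005), 173–201.

[Le] Lecomte, F., *Rigidité des groupes de Chow*, Duke Math. J. **53** (1986).

[Ot] Otwinowska, A., *Remarques sur les groupes de Chow des hypersurfaces de petit degré*, C. R. Acad. Sci. Paris **329** (1999), 51–56.

[Ro] Rojtman, A. A., *The torsion of the group of 0-cycles modulo rational equivalence*, Ann. of Math. **111** (1980), 553–569.

[Ro-Sr] Rosenschon, A. and Srinivas, V., *The Griffiths group of the generic abelian 3-fold*, in Cycles, Motives and Shimura Varieties, Tata Inst. Fund. Res. (2010).

[Sca] Scavia, F., *Varieties over $\bar{\mathbb Q}$ with infinite Chow groups modulo almost all primes*, J. London Math. Soc. **110** (2024).

[Sch1] Schoen, C., *On certain exterior product maps of Chow groups*, Math. Res. Lett. **7** (2000), 177–194.

[Sch2] Schoen, C., *Complex varieties for which the Chow group mod $n$ is not finite*, J. Algebraic Geom. **11** (2002), 41–100.

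[Sch3] Schoen, C., *Specialization of the torsion subgroup of the Chow group*, Math. Z. **252** (2006).

[Schr] Schreieder, S., *Infinite torsion in Griffiths groups*, J. Eur. Math. Soc. **27** (2025).

[Sh-Ka] Shioda, T. and Katsura, T., *On Fermat varieties*, Tôhoku Math. J. **31** (1979), 97–115.

[To] Totaro, B., *Complex varieties with infinite Chow groups modulo 2*, Ann. of Math. **183** (2016), 363–375.

[Vo] Voisin, C., Hodge Theory and Complex Algebraic Geometry II, Cambridge University Press (2003).
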